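\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Om}{\Omega}
\newcommand{\bOm}{\overline\Omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Lagrangian controllability with no-slip walls]{Exact Lagrangian controllability of the Navier--Stokes equations with no-slip walls}
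\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the 3D Navier--Stokes equations in a smooth bounded domain with the no-slip condition. We prove that a smooth force supported in an arbitrary open set can, in any given time and from any smooth initial velocity, bring the fluid to rest and put every particle of a given compact set exactly at a prescribed position. The target is constrained only by incompressibility and isotopy. When the control acts on an arbitrary open part of the boundary, we obtain approximate Lagrangian controllability in any given time, with a patch that never leaves the domain and a fluid that ends at rest. The particles are moved by the Stokes drift of rapidly oscillating potential flows. A density theorem of Calder\'on type shows that this drift can be prescribed while the oscillation at the wall is kept small enough for its boundary layer to be stable.
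\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Setting}
Let $\Om\subset\R^3$ be a bounded connected open set with smooth boundary $\Gamma$. It is filled with a viscous incompressible fluid which sticks to the wall and on which we act by a force $f$:
\begin{equation}\label{NS}
\begin{cases}
\p_tu+u\cdot\na u-\Delta u+\na p=f,\qquad \dive u=0&\text{in }(0,T)\times\Om,\\
u=0&\text{on }(0,T)\times\Gamma,\\
u(0)=u_0&\text{in }\Om.
\end{cases}
\end{equation}
The datum $u_0$ belongs to the space $H^1_{0,\sigma}(\Om)$ of divergence-free fields of $H^1_0(\Om)$. A strong solution is one in the class
\begin{equation}\label{class}
C([0,T];H^1(\Om))\cap L^2(0,T;H^2(\Om)).
\end{equation}
The particles follow the flow $\phi^u_t$, defined by $\p_t\phi^u_t=u(t,\phi^u_t)$ and $\phi^u_t=\id$ at the initial time. Lagrangian controllability asks which maps $\phi^u_T$ a localized control can produce.

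For an open set $D$, let $\cG(D)$ be the group of time-one maps of smooth, time-dependent, divergence-free vector fields with compact support in $D$. The flow of any smooth divergence-free field tangent to $\Gamma$ agrees, on any compact subset of $\Om$, with an element of $\cG(\Om)$ (Lemma~\ref{cutoff}). So $\cG(\Om)$ contains all the targets that one can hope to reach on a compact set.

\subsection{First main result: small-time global exact Lagrangian controllability}

\begin{theorem}\label{th1}
Let $\omega\subset\Om$ be a non-empty open set, let $T>0$ and let $u_0\in H^1_{0,\sigma}(\Om)\cap C^\infty(\Om)$. For every compact set $K\subset\Om$ and every $\Phi\in\cG(\Om)$ there is a force $f\in C_c^\infty((0,T)\times\omega)$ such that \eqref{NS} has a strong solution $u$, smooth on $(0,T]\times\bOm$, with
\[
u(T)=0\qquad\text{and}\qquad \phi^u_T(x)=\Phi(x)\quad\text{for all }x\in K.
\]
\end{theorem}

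The set $K$ may fill all of $\Om$ except an arbitrarily thin collar. For instance, a compactly supported distribution of dye can be turned exactly into any of its rearrangements by $\cG(\Om)$, and it then stays in place.

For incompressible fluids, the earlier results that we know on the motion of sets of particles are approximate. Glass and Horsin treated the Euler equations \cite{GH1,GH2} (see also \cite{HK}) and the steady Stokes equations \cite{GH3}. On the torus, Nersesyan \cite{Ner} controlled the velocity and the flow approximately by a finite-dimensional force acting everywhere; see also \cite{AK}. A local exact result is known for one-dimensional compressible flows \cite{KSV}.

\begin{remark}
If the particles are forgotten, the conclusion $u(T)=0$ is the global null controllability property asked for by J.-L.~Lions \cite{Lions}. The results of \cite{CMS,LSZ} give it for Navier conditions, and those of \cite{CMSZ,LSZ2} give it for the no-slip condition with an additional small force in the whole domain. We need a version in which a patch of fluid stays confined, and we prove it from scratch (Proposition~\ref{rest}). The subject of this paper is the Lagrangian conclusion.
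\end{remark}

\subsection{Second main result: Lagrangian controllability from the boundary in a prescribed time}

We now set $f=0$ and act on a non-empty open part $\Sigma$ of $\Gamma$. As usual the control is implicit: it is the trace of the solution on $\Sigma$. Following \cite{GH2}, we require the patch to remain in $\Om$. By a \emph{smooth ball} we mean the image of the closed unit ball under a smooth embedding.

\begin{theorem}\label{th2}
Let $T>0$, $k\in\mathbb N$ and $\eta>0$. Let $K\subset\Om$ be a smooth ball, let $\Phi\in\cG(\Om)$, and let $u_0\in H^1_{0,\sigma}(\Om)$. If $k\geq1$, assume that $u_0$ is smooth near $K$. Then there is $u$ in the class \eqref{class}, smooth on $(0,T]\times\bOm$, which solves the Navier--Stokes equations in $\Om$ with $f=0$, $u(0)=u_0$ and $u=0$ on $\Gamma\setminus\Sigma$, and which satisfies
\[
u(T)=0,\qquad \phi^u_t(K)\subset\Om\ \text{ for all }t\in[0,T],\qquad \|\phi^u_T-\Phi\|_{C^k(K)}<\eta .
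\]
\end{theorem}

If two surfaces bound smooth balls of the same volume in $\Om$, Krygin's theorem \cite{Kry} provides $\Phi\in\cG(\Om)$ mapping one onto the other. Theorem~\ref{th2} therefore gives approximate Lagrangian controllability in the sense of \cite{GH2}.

The closest result is due to Liao, Sueur and Zhang \cite{LSZ}. They proved this property for the Navier slip-with-friction condition, at some small time which cannot be chosen in advance. The no-slip case is described as open by Higaki, Liao and Sueur \cite{HLS}, who treat walls made of very small holes. The restriction on the time, which is also present in \cite{GH2}, is due to a possible blow-up caused by the vorticity of the patch: this vorticity cannot be flushed out of the domain. Theorem~\ref{th2} handles the no-slip condition and removes the restriction on the time. It also controls each particle of the patch, and not only the shape of its boundary.

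\begin{remark}
One should not expect $\eta=0$ in Theorem~\ref{th2}, or $K=\Om$ in Theorem~\ref{th1}. Solutions are analytic in space away from the control \cite{Kah}, so that for $u_0=0$ the flow is analytic near the particles which never meet the control. This applies to all of $K$ in Theorem~\ref{th2}, and to a neighbourhood of the wall in Theorem~\ref{th1}. A similar obstruction is noted in \cite{GH2}. This remark is not used below.
\end{remark}

\subsection{Organization of the rest of the paper}
Section~\ref{s2} reduces Theorem~\ref{th1} to three intermediate results, Theorems~\ref{relax}, \ref{brake} and~\ref{local}. Section~\ref{s3} proves a density theorem for brackets of potential flows, and Section~\ref{s4} justifies two boundary layer expansions. With these tools, Theorem~\ref{relax} is proved in Section~\ref{s5} and Theorem~\ref{brake} in Section~\ref{s6}. Section~\ref{s7} contains the proof of Theorem~\ref{th2}, and the appendix that of Theorem~\ref{local}.

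\section{Scheme of proof of Theorem \ref{th1}}\label{s2}

The method of \cite{CMS,LSZ} uses one fast potential flow with a displacement of order one. At a no-slip wall such a flow creates a Prandtl layer. We use instead potential flows of amplitude $h^{-1}$ which oscillate with a period of order $h^2$. Their boundary layer is linear at leading order, and it is stable if the amplitude at the wall is a small multiple of $h^{-1}$. On average they move the particles and the vorticity with a velocity of order one, the Stokes drift.

The averaged equation is that of Craik and Leibovich \cite{CL}. The slip generated by the layer is the classical steady streaming \cite{Ril}; formal expansions in this regime can be found in \cite{IM}. Producing brackets by fast oscillations is a standard device of geometric control \cite{SL}, which was brought to fluids in \cite{AS}.

\subsection{Notation and classical facts}
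We may assume that $\omega$ is a ball with closure in $\Om$. We write $\PP$ for the Leray projector, $\cA$ for the Stokes operator with the no-slip condition, $\|\cdot\|$ for the norm of $L^2(\Om)$, and $\rho=\dist(\cdot,\Gamma)$. Hardy's inequality reads $\|r/\rho\|\le C_H\|\na r\|$ for $r\in H^1_0(\Om)$. We set
\[
[a,b]=a\cdot\na b-b\cdot\na a,\qquad L_w\alpha=\curl\alpha\times w+\na(w\cdot\alpha).
\]
Thus $L_w$ is the Lie derivative of $\alpha$, seen as a $1$-form. It maps gradients to gradients, and $L_aL_b-L_bL_a=L_{[a,b]}$. For a diffeomorphism $Y$, we denote by $Y^*$ and $Y_*$ the pull-back and push-forward of $1$-forms, and by $Y^\sharp a=(DY)^{-1}a\circ Y$ the pull-back of vector fields.

A \emph{controlled solution} on $I=[t_0,t_1]$ is a solution of \eqref{NS} which is smooth on $I\times\bOm$ and whose force belongs to $C^\infty_c((t_0,t_1)\times\omega)$. Controlled solutions can be concatenated. A datum is \emph{compatible} if it is the initial value of a solution without force which is smooth up to the initial time.

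We shall also consider, for a smooth divergence-free field $w$ tangent to $\Gamma$, the system
\begin{equation}\label{D}
\p_tv+\curl v\times(v+w)-\Delta v+\na q=f,\qquad\dive v=0\qquad\text{in }I\times\Om.
\end{equation}
The following facts are classical; see \cite{Hey,Tem,Ser} for the first two, \cite{Giga} for the third and \cite{ABDG} for the last.

\begin{itemize}
\item[(F1)] For $u_0\in H^1_{0,\sigma}$ and smooth $f$, \eqref{NS} has a unique local strong solution, which continues as long as its $H^1$ norm is bounded. It is smooth on $\bOm$ at positive times, and $\na u\in L^1_tL^\infty_x$. If $u_0$ is smooth in an open subset of $\Om$, then all space derivatives of $u$ are bounded on its compact subsets, up to $t=0$.
\item[(F2)] Consider a smooth solution of \eqref{D} on $I\times\bOm$. Perturb $w$, $f$, the initial value and the (tangential) boundary value by amounts tending to $0$ in $C^\infty$, keeping the compatibility conditions of all orders. Then the perturbed solutions eventually exist on $I$, and they converge in $C^\infty(I\times\bOm)$.
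\item[(F3)] If $\|u_0\|_{L^4}$ is small, the solution of \eqref{NS} with $f=0$ exists on $[0,T]$, and $\|u(t)\|_{L^\infty}\le Ct^{-3/8}\|u_0\|_{L^4}$. Moreover $\|u(t)\|_{C^k}\le C_{k,\tau}\|u_0\|_{L^4}$ for $t\geq\tau>0$.
\item[(F4)] In a smooth bounded domain, a divergence-free field with zero flux through each boundary component is the curl of a potential. The potential can be chosen by a linear operator which is bounded from $H^k$ to $H^{k+1}$ for all $k$.
\end{itemize}

\subsection{A relaxed system}
Let $w=\PP g$ with $g\in C_c^\infty((t_0,t_1)\times\omega)$, and let $f\in C_c^\infty((t_0,t_1)\times\omega)$. Since $w-g$ is a gradient, a direct computation shows that
\begin{equation}\label{back}
\begin{gathered}
\text{if $v$ is a smooth solution of \eqref{D} with $v=-w$ on $\Gamma$, then $u=v+w$}\\
\text{is a controlled solution, with force }f+\p_tg-\Delta g+\curl g\times u.
\end{gathered}
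\end{equation}
So in \eqref{D} the field $w$ is a control, provided that it has this special form. Our first result removes this proviso.

A \emph{drift} on $I$ is a field $V=\curl A$ with $A\in C_c^\infty((t_0,t_1)\times\Om)$. It is \emph{supported in} $D$ if $A$ is. A \emph{relaxed trajectory} is a pair $(v,V)$, where $V$ is a drift and $v$ is a smooth solution of \eqref{D} with $w=V$, with $v=0$ on $\Gamma$, and with some $f\in C_c^\infty((t_0,t_1)\times\omega)$.

\begin{theorem}\label{relax}
Let $(v,V)$ be a relaxed trajectory on $I=[t_0,t_1]$. There are controlled solutions $u^n$ on $I$ with the following properties.
\begin{itemize}
\item[(i)] $u^n(t_0)=v(t_0)$, and $u^n(t_1)\to v(t_1)$ in $C^\infty(\bOm)$.
\item[(ii)] $\phi^{u^n}_t=\Psi^n_t\circ\phi^{y^n}_t$. Here the diffeomorphisms $\Psi_t^n$ of $\bOm$ converge to the identity uniformly on $I\times\bOm$, and are the identity at $t_0$ and $t_1$. The fields $y^n$ are smooth, divergence free and tangent to $\Gamma$, and $y^n\to v+V$ in $L^1(I;C^k(K))$ for all $k$ and all compact sets $K\subset\Om$.
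\end{itemize}
\end{theorem}

By Gronwall's lemma, (ii) implies that $\phi_t^{u^n}\to\phi_t^{v+V}$ uniformly on $I\times K$, and in $C^k(K)$ at $t=t_1$.

\subsection{Reduction to motions from rest to rest}
The relaxed system can be almost stopped without letting a given ball escape.

\begin{theorem}\label{brake}
Let $D\subset\Om$ be open, and let $K\subset D$ be either empty or a smooth ball disjoint from $\omega$. Let $u_0$ be compatible. There are a compact set $K'\subset D$ and relaxed trajectories $(v^n,V^n)$ on $I$ such that $v^n(t_0)=u_0$, $v^n(t_1)\to0$ in $C^\infty(\bOm)$, and $\phi_t^{v^n+V^n}(K)\subset K'$ for all $t\in I$.
\end{theorem}

The third ingredient is a smooth version of the local null controllability theorem of \cite{FGIP}.

\begin{theorem}\label{local}
Let $u_0^n$ be compatible data tending to $0$ in $C^\infty(\bOm)$. For large $n$ there are controlled solutions $u^n$ on $I$ with $u^n(t_0)=u_0^n$ and $u^n(t_1)=0$, and $u^n\to0$ in $C^\infty(I\times\bOm)$.
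\end{theorem}

These three theorems have the following consequences, on any interval $I$.

\begin{proposition}\label{rest}
Let $D$, $K$ and $u_0$ be as in Theorem~\ref{brake}. There is a controlled solution $u$ on $I$ with $u(t_0)=u_0$, $u(t_1)=0$ and $\phi^u_t(K)\subset D$ for all $t\in I$.
\end{proposition}

\begin{proof}
On the first half of $I$, apply Theorem~\ref{brake}, and then Theorem~\ref{relax} to each relaxed trajectory. A diagonal choice gives controlled solutions whose final values tend to $0$ in $C^\infty$ and whose flows keep $K$ in a fixed compact subset of $D$. On the second half apply Theorem~\ref{local}. The displacements there tend to zero.
\end{proof}

\begin{proposition}\label{restrest}
For every drift $V$ on $I$ there are controlled solutions $u^n$ with $u^n(t_0)=u^n(t_1)=0$ which satisfy property \emph{(ii)} of Theorem~\ref{relax} with $v=0$.
\end{proposition}

\begin{proof}
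Choose $t'<t_1$ beyond the support of $V$. The pair $(0,V)$ is a relaxed trajectory on $[t_0,t']$, to which we apply Theorem~\ref{relax}. On $[t',t_1]$ we apply Theorem~\ref{local}, and we set $\Psi^n_t=\id$ and $y^n=u^n$.
\end{proof}

\subsection{Kinematic lemmas}
The lemmas of this subsection are variants of classical facts. The third is Moser's method \cite{Mos}, and the fourth is the fragmentation argument used in the study of diffeomorphism groups \cite{Ban}.

\begin{lemma}\label{cutoff}
Let $y$ be smooth on $I\times\bOm$, divergence free and tangent to $\Gamma$. Let $K$ be compact and $D\subset\Om$ open, with $\phi^y_t(K)\subset D$ for all $t$. On any time interval there is a drift supported in $D$ whose final flow map agrees with that of $y$ near $K$.
\end{lemma}

\begin{proof}
Write $y=\curl A$ by (F4). Multiply $A$ by a function of $C_c^\infty(D)$ equal to $1$ near $\bigcup_t\phi^y_t(K)$, and reparametrize time.
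\end{proof}

\begin{lemma}\label{tour}
Let $U\subset\Om$ be a connected open set containing $\omega$. Every point of $U$ is the centre of a ball $B\Subset U$ such that the flow of some drift supported in $U$ takes $\overline B$ into $\omega$.
\end{lemma}

\begin{proof}
Join the point to $\omega$ by a smooth path $\gamma$ in $U$ which is constant near its ends. Take $A=\frac12\chi(x-\gamma(t))\,\gamma'(t)\times(x-\gamma(t))$, where $\chi$ has small support and equals $1$ near $0$. The flow translates a small ball along $\gamma$.
\end{proof}

\begin{lemma}\label{moser}
Let $D\subset\R^3$ be open and connected, and let $(H_s)_{s\in[0,1]}$ be a smooth isotopy of $D$, with compact support and with $H_0=\id$. Assume that $H_1$ preserves volume near a relatively closed set $C\subset D$, and that $D\setminus C$ is connected or empty. Then some $Y\in\cG(D)$ agrees with $H_1$ on $C$.
\end{lemma}

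\begin{proof}
Let $J_s=\det DH_s$. The function $J_s-1$ has compact support and zero integral. Hence $J_s-1=\dive\beta_s$ for a smooth compactly supported family with $\beta_0=0$. Also $J_1-1=\dive\beta'$ with $\beta'\in C_c^\infty(D\setminus C)$. After adding $s(\beta'-\beta_1)$ to $\beta_s$, we have $\beta_1=\beta'$. Let $m_s$ be the time-one map of the field $-\beta_s/(1+\lambda(J_s-1))$, with time variable $\lambda\in[0,1]$. Then $H_s\circ m_s$ preserves volume, $m_0=\id$, and $m_1=\id$ on $C$. Take $Y=H_1\circ m_1$.
\end{proof}

\begin{lemma}\label{frag}
Let the compact set $K$ be covered by open balls $B_1,\dots,B_N\Subset\Om$. Let $y^n$ be divergence-free fields tangent to $\Gamma$, defined on time intervals $I_n$. Assume that $\int_{I_n}\|y^n\|_{C^k(K')}\,dt$ is finite and tends to $0$, for all $k$ and all compact sets $K'\subset\Om$. Then, for large $n$, the final flow map of $y^n$ agrees on $K$ with a product $g_N\circ\dots\circ g_1$, where $g_j\in\cG(B_j)$.
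\end{lemma}

\begin{proof}
Apply (F4) in $\{\rho>\delta\}$, with $\delta$ small. This gives $y^n=\curl A^n$ near the balls, with $A^n\to0$ in $L^1_tC^k_x$. Choose $\chi_j\in C_c^\infty(B_j)$ with sum $1$ near $K$. Let $Y^j$ be the final flow map of $\curl((\chi_1+\dots+\chi_j)A^n)$, and $Y^0=\id$. All these flows tend to the identity in $C^1$, uniformly in time. In particular $Y^N$ is the final flow map of $y^n$ on $K$ for large $n$.

Set $g_j=Y^j\circ(Y^{j-1})^{-1}$. The two fields which generate $Y^j$ and $Y^{j-1}$ have the same trajectories as long as these avoid $\supp\chi_j$. So $g_j$ has compact support in $B_j$ for large $n$. It is smooth, volume preserving and $C^1$-close to the identity. Lemma~\ref{moser}, with $C=D=B_j$ and $H_s=\id+s(g_j-\id)$, shows that $g_j\in\cG(B_j)$.
\end{proof}

\subsection{From approximate to exact controllability}
Inside $\omega$ the velocity can be changed at will, without any effect on the velocity elsewhere. We lead each piece of $K$ through $\omega$, and during its stay we correct in advance the error which it would have at the final time.

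\begin{proposition}
Theorems~\ref{relax}, \ref{brake} and~\ref{local} imply Theorem~\ref{th1}.
\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to $u_0=0$.} Let the fluid evolve without force for a short time $\tau$. By (F1), $u(\tau)$ is compatible. By (F1) and Lemma~\ref{frag}, if $\tau$ is small, $\phi^u_\tau$ agrees on $K$ with an element of $\cG(\Om)$. Then apply Proposition~\ref{rest} on $[\tau,T/2]$, with the empty set in place of the ball. By Lemma~\ref{cutoff}, $\phi^u_{T/2}$ agrees on $K$ with some $\Theta\in\cG(\Om)$. Replacing $K$ by $\Theta(K)$ and $\Phi$ by $\Phi\circ\Theta^{-1}$, and renaming the time interval, we may assume that $u_0=0$.

\smallskip
\textbf{Step 2: the carrying motion.} Cover $K$ by balls $B_1,\dots,B_N$ given by Lemma~\ref{tour} with $U=\Om$. We build a drift $V$ on $[0,T]$. For $j=1,\dots,N$ in turn, it takes $\overline{B_j}$ into $\omega$, vanishes during an open time interval $I_j$, and then undoes its motion. Finally it realizes $\Phi$ on $K$, by Lemma~\ref{cutoff}. Let $u^n$ be given by Proposition~\ref{restrest}. For large $n$,
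\begin{equation}\label{visit}
\phi^{u^n}_t(\overline{B_j})\subset\omega\qquad\text{for }t\in I_j,\ 1\le j\le N.
\end{equation}
The isotopy $(\phi^V_t)^{-1}\circ\phi^{y^n}_t$ is the flow of $(\phi^V_t)^\sharp(y^n-V)$. This field satisfies the assumptions of Lemma~\ref{frag}, and so does its time reversal, which generates the inverse map. Since $\phi^{u^n}_T=\phi^{y^n}_T$, we can fix $n$ such that \eqref{visit} holds and
\begin{equation}\label{error}
(\phi^{u^n}_T)^{-1}\circ\Phi=g_N\circ\dots\circ g_1\quad\text{on }K,\qquad g_j\in\cG(B_j).
\end{equation}

\textbf{Step 3: the correction.} Choose a smooth divergence-free field $\xi$, with compact support in $\bigcup_jI_j\times B_j$, whose flow over $I_j$ is $g_j$. Let $\xi'(t)$ be the push-forward of the vector field $\xi(t)$ by $\phi^{u^n}_t$. It is divergence free, and by \eqref{visit} it has compact support in $(0,T)\times\omega$. Therefore $u=u^n+\xi'$ is again a controlled solution: the force is only changed by
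\[
\p_t\xi'-\Delta\xi'+u^n\cdot\na\xi'+\xi'\cdot\na u .
\]
We have $u(T)=0$ and $\phi^u_t=\phi^{u^n}_t\circ\phi^\xi_t$. By \eqref{error}, $\phi^u_T=\Phi$ on $K$.
\end{proof}

\section{Brackets of potential flows which are small on the wall}\label{s3}

Let $\cW=\{\PP g:\ g\in C^\infty_c(\omega)\}$. Its elements are smooth, divergence free, tangent to $\Gamma$, and potential outside $\omega$.

\begin{proposition}\label{dense}
Let $A\in C_c^\infty(\Om)$, $m\geq2$ and $\e>0$. There are finitely many $a_j,b_j\in\cW$ such that
\[
\Big\|\sum_j[a_j,b_j]-\curl A\Big\|_{H^m(\Om)}\le\e,\qquad \sum_j\big(\|a_j\|_{H^m(\Gamma)}^2+\|b_j\|_{H^m(\Gamma)}^2\big)\le\e .
\]
\end{proposition}

This is related to the linearized Calder\'on problem with partial data. From Dos Santos Ferreira, Kenig, Sj\"ostrand and Uhlmann \cite{DKSU} we borrow the combination of Runge approximation, Kelvin transform and harmonic exponentials. We conclude with a Laplace transform in one variable.

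\begin{proof}
Write $|a|_\Gamma=\|a\|_{H^m(\Gamma)}$. The sums $\sum[a_j,b_j]$ which satisfy the second inequality form a convex symmetric set. Suppose that $\curl A$ is not in its closure. By the Hahn--Banach theorem there is a continuous linear form $\ell$ on $H^m(\Om)$ which is bounded on this set and satisfies $\ell(\curl A)\ne0$. Define a distribution on $\R^3$ by $\langle\cB,\psi\rangle=\ell(\curl\psi|_\Om)$. It is divergence free and supported in $\bOm$. Since $[a,b]=\curl(b\times a)$, homogeneity in $a$ and $b$ gives
\begin{equation}\label{bil}
|\langle\cB,a\times b\rangle|\le C|a|_\Gamma|b|_\Gamma\qquad\text{for }a,b\in\cW .
\end{equation}
We shall prove that $\cB=0$ in $\Om$, which contradicts $\langle\cB,A\rangle\neq0$.

\smallskip
\textbf{Step 1: $\cB=0$ in $\omega$.} Any divergence-free $a\in C_c^\infty(\omega)$ belongs to $\cW$, and $|a|_\Gamma=0$. Any affine divergence-free field $b$ agrees near $\supp a$ with an element of $\cW$. So \eqref{bil} gives $\langle\cB\times b,a\rangle=0$. Hence
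\[
0=\curl(\cB\times b)=b\cdot\na\cB-\cB\cdot\na b\qquad\text{in }\omega .
\]
Constant fields $b$ show that $\cB$ is constant in $\omega$. Linear fields then show that this constant is zero.

\smallskip
\textbf{Step 2: moving the sources.} Let $G$ be the component of $\Om\setminus\supp\cB$ containing $\omega$, and suppose that $G\ne\Om$. Take a point of $G$ very close to a point of $\Om\cap\p G$, and make it the origin. Then
\[
r:=\dist(0,\supp\cB)<R:=\dist(0,\Gamma).
\]
Pick $x_0\in\supp\cB$ with $|x_0|=r$. Set $e=x_0/r$ and $c=1/r-1/R>0$, and define $r'<r$ by $1/r'=1/r+c/4$.

Let $G'\Subset G$ be a connected open set which contains $B(0,r')$ and meets $\omega$. Let $\chi$ be smooth, equal to $0$ on $G'$ and to $1$ outside a compact subset of $G$. Then
\begin{equation}\label{cont}
|\langle\cB,a\times b\rangle|\le C\|\chi a\|_{H^{m+1}(\Om)}\|\chi b\|_{H^{m+1}(\Om)}
\end{equation}
for all smooth $a$ and $b$.

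We claim that $\chi\PP g$ is in the closure of $\chi\cW$ in $H^{m+1}(\Om)$ for every $g\in C_c^\infty(G')$. Indeed, let $\mu$ be a continuous linear form which vanishes on $\chi\cW$, and consider the distribution $g\mapsto\mu(\chi\PP g)$ on $G'$. It vanishes on gradients, because $\PP$ does. It vanishes on curls, because then $\chi\PP g=\chi g=0$. So it is harmonic. It is zero on $G'\cap\omega$, hence on $G'$, and the claim follows.

By \eqref{cont}, inequality \eqref{bil} thus holds for $a,b\in\PP\, C_c^\infty(B(0,r'))$. With a larger constant, it holds for complex fields of this form.

\smallskip
\textbf{Step 3: harmonic exponentials.} Let $\kappa(x)=x/|x|^2$ and $X_0=\kappa(x_0)$. For $\zeta\in\mathbb C^3$ with $\zeta\cdot\zeta=0$ and $\operatorname{Re}\zeta=se$, $s\geq1$, the Kelvin transform
\[
\varphi_\zeta(x)=|x|^{-1}\exp\big(\zeta\cdot(\kappa(x)-X_0)\big)
\]
is harmonic for $x\neq0$. Up to powers of $|\zeta|$, each of its derivatives is $O(e^{cs/4})$ on $\{|x|\geq r'\}$ and $O(e^{-cs})$ on $\Gamma$.

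Fix $\vartheta$ smooth, equal to $0$ near the origin and to $1$ for $|x|\geq r'/2$. Fix $\vartheta_0\in C_c^\infty(B(0,r'))$ with integral $1$. Let $\psi_\zeta$ solve
\[
\Delta\psi_\zeta=\vartheta_0\int_\Gamma\p_n\varphi_\zeta\quad\text{in }\Om,\qquad \p_n\psi_\zeta=\p_n\varphi_\zeta\quad\text{on }\Gamma .
\]
Up to powers of $|\zeta|$, $\na\psi_\zeta$ is $O(e^{-cs})$ in $H^{m+1}(\Om)$. The function $\Delta(\vartheta\varphi_\zeta-\psi_\zeta)$ has compact support in $B(0,r')$ and zero integral. So it equals $\dive g$ for some $g\in C_c^\infty(B(0,r'))$. Then
\[
a_\zeta:=\na(\vartheta\varphi_\zeta-\psi_\zeta)-g=\PP(-g)
\]
is admissible in \eqref{bil}, and $\chi a_\zeta=\chi\na\varphi_\zeta-\chi\na\psi_\zeta$.

Fix $k\geq0$ and an orthonormal basis $(e,e',e'')$. For large $\lambda$ set
\[
\xi=\lambda e+ike',\qquad \eta_1=i\sqrt{\lambda^2-k^2}\,e'',\qquad\eta_2=ke+i\lambda e' .
\]
These vectors are orthogonal for the bilinear product, and $\eta_l\cdot\eta_l=-\xi\cdot\xi$. For $l=1$ or $2$, the vectors $\zeta_\pm=(\xi\pm\eta_l)/2$ are therefore null, and their real parts are $s_\pm e$ with $s_\pm=\lambda/2+O(1)$. Apply \eqref{bil} to $a_{\zeta_\pm}$, and estimate the terms containing $\psi_{\zeta_\pm}$ by \eqref{cont}. Up to powers of $\lambda$ all errors are $O(e^{-3c\lambda/8})$, so that
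\begin{equation}\label{small}
\langle\cB,\na\varphi_{\zeta_+}\times\na\varphi_{\zeta_-}\rangle=O(e^{-c\lambda/4})\qquad\text{as }\lambda\to+\infty.
\end{equation}

\textbf{Step 4: a support argument.} Let $J=\curl\cB$. Define a distribution $M$ in the variable $X=\kappa(x)$ by
\[
\langle M,\psi\rangle=\langle J,|x|^{-2}\kappa^*\psi\rangle .
\]
It is supported in $\{|X|\le1/r\}$. We have
\begin{gather*}
2\na\varphi_{\zeta_+}\times\na\varphi_{\zeta_-}=\curl(\varphi_{\zeta_+}\na\varphi_{\zeta_-}-\varphi_{\zeta_-}\na\varphi_{\zeta_+}),\\
\varphi_{\zeta_+}\na\varphi_{\zeta_-}-\varphi_{\zeta_-}\na\varphi_{\zeta_+}=-|x|^{-2}\kappa^*\big(e^{\xi\cdot(X-X_0)}\eta_l\big).
\end{gather*}
So \eqref{small} says that $\langle M,e^{\xi\cdot(X-X_0)}\eta_l\rangle=O(e^{-c\lambda/4})$ for $l=1,2$. For a fixed vector $\gamma$, the vector $\xi\times\gamma$ is a combination of $\eta_1$ and $\eta_2$ with bounded coefficients. Hence
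\begin{equation}\label{lap}
\langle\curl M,e^{(\lambda e+ike')\cdot(X-X_0)}\gamma\rangle=O(e^{-c\lambda/4}).
\end{equation}

Now let $\mathcal T$ be a compactly supported distribution on $\R$ such that $\langle\mathcal T,e^{\lambda s}\rangle=O(e^{-a\lambda})$ as $\lambda\to+\infty$. The entire function $e^{a\lambda}\langle\mathcal T,e^{\lambda s}\rangle$ has exponential type. It is bounded on the positive axis and polynomially bounded on the imaginary axis. By the Phragm\'en--Lindel\"of principle in two quadrants, it is polynomially bounded for $\operatorname{Re}\lambda\geq0$. By the Paley--Wiener--Schwartz theorem, $\supp\mathcal T\subset(-\infty,-a]$.

We apply this to the Fourier transform of $\curl M$ in the directions orthogonal to $e$, at each frequency $ke'$. The rate in \eqref{lap} does not depend on the frequency. So $\curl M=0$ in the half-space $\{e\cdot(X-X_0)>-c/4\}$, and $M=\na q$ near $X_0$.

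On the other hand, $\dive J=0$ means that $\dive(|X|^{-2}M)=0$. Thus $q$ solves an elliptic equation with analytic coefficients, and $M$ is analytic near $X_0$. As $M$ vanishes for $|X|>1/r$, it vanishes near $X_0$. Hence $\curl\cB=0$ and $\dive\cB=0$ near $x_0$, so $\cB$ is harmonic there. Since $\cB=0$ for $|x|<r$, we get $x_0\notin\supp\cB$. This contradiction shows that $G=\Om$.
\end{proof}

\section{Boundary layer expansions and remainder estimates}\label{s4}

We study \eqref{D} with the boundary condition $v=-w$, in two regimes. Let $t_0=0$, let $h>0$ be small, and set $\theta=t/h^2$ and $z=\rho/h$.

\begin{itemize}
\item[(P)] \emph{Periodic regime.} Here $t\in I$, $f$ is independent of $h$, and $w=h^{-1}W(t,\theta,x)$. The field $W$ is a trigonometric polynomial in $\theta$ with zero mean. Its coefficients are finite sums of products of a function in $C_c^\infty((t_0,t_1))$ and a field in $\cW$. All profiles will be smooth in $t$ and trigonometric polynomials in $\theta$, and $\p_t$ acts on them as $h^{-2}\p_\theta+\p_t$.
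\item[(I)] \emph{Impulsive regime.} Here $\theta\in[0,1]$, $w=h^{-2}V(\theta,x)$ for a drift $V$, and $f=h^{-2}F(\theta,x)$ with $F\in C_c^\infty((0,1)\times\omega)$. The profiles depend on time through $\theta$ only.
\end{itemize}

We say that a family of functions is \emph{negligible} if all its derivatives are $O(h^N)$ for every $N$.

\subsection{The layer equations}
Near $\Gamma$ we use the coordinates $(x',\rho)$, where $x'\in\Gamma$ is the nearest point. We set $\nu=\na\rho$, and split vectors as $B=B^\tau+B^\nu\nu$. With a cut-off $0\le\chi(\rho)\le1$ equal to $1$ near $\Gamma$, we look for
\begin{equation}\label{ansatz}
v\sim\sum_{k\geq0}h^kv_k+\chi(\rho)\sum_{k\geq-1}h^kB_k .
\end{equation}
The interior profiles $v_k$ are smooth in $x\in\bOm$. The layer profiles $B_k$ are smooth in $(x',z)$ and of Schwartz class in $z\geq0$. We put $v_{-1}=W$ in regime (P), and $v_{-1}=0$ in regime (I).

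Let $U$ be the series obtained from $\sum_{k\geq-1}h^kv_k$ by Taylor expansion at $\rho=0$ and the substitution $\rho=hz$. Let $B=\sum h^kB_k$ and $\cU=U+B=\sum h^k\cU_k$. We call \eqref{ansatz} a \emph{formal solution} if the following hold order by order in $h$. First, $\sum_{k\geq0}h^kv_k$ solves \eqref{D} for some pressure series. Second, for some layer pressure $\pi=\sum_{k\geq-2}h^k\pi_k$,
\begin{equation}\label{layer}
\begin{gathered}
(h^{-2}\p_\theta+\p_t-\Delta)B+\cU\cdot\na B+B\cdot\na U+\na\pi=0,\\
\dive B=0,\qquad \cU|_{z=0}=0 .
\end{gathered}
\end{equation}
In these equations $\na=h^{-1}\nu\p_z+\na'$ and $\Delta=h^{-2}\p_z^2+h^{-1}(\Delta\rho)\p_z+\Delta'$. The primed operators are tangential, and all coefficients are expanded in powers of $hz$. Near $\Gamma$ the force vanishes and $w$ is zero or a harmonic gradient. So $U$ solves the Navier--Stokes equations there, and \eqref{layer} says that $U+B$ solves them too.

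\begin{lemma}\label{triang}
System \eqref{layer} takes the form, for $k\geq-1$,
\begin{equation}\label{Bk}
\p_zB_k^\nu=\mathsf d_k,\qquad\p_z\pi_{k-1}=\mathsf e_k,\qquad(\p_\theta-\p_z^2)B_k^\tau=\mathsf f_k,\qquad B_k|_{z=0}=-v_k|_\Gamma .
\end{equation}
The sources are of Schwartz class in $z$ and are determined by the $v_j$, $B_j$, $\pi_{j-1}$ with $j\le k-1$. They vanish for $k=-1$, and on any open set of times where these $B_j$ and $\pi_{j-1}$ vanish. The decaying solution of the first equation satisfies $\int_\Gamma B^\nu_k|_{z=0}=0$.
\end{lemma}

\begin{proof}
The first equation is the term of order $h^{k-1}$ in $\dive B=0$. It determines $B^\nu_k$ from the previous profiles. In particular $B^\nu_{-1}=0$, and so $\cU^\nu_{-1}=0$.

Consider the order $h^{k-2}$ in the momentum equation. The linear terms give $(\p_\theta-\p_z^2)B_k+\nu\p_z\pi_{k-1}$, plus terms of lower index. The series $\cU$, $B$, $\na'B$ and $\na U$ all start at the index $-1$. So their products involve only indices $\le k-1$ at this order. There remains
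\[
\sum_{i+j=k-1}\cU^\nu_i\,\p_zB_j .
\]
Here $j\le k-1$ because $\cU_{-1}^\nu=0$, and $i\le k$. By the boundary condition, $\cU_k^\nu$ is $B^\nu_k-B^\nu_k|_{z=0}$ plus Taylor coefficients of the previous $v_j$. So it is already known. The normal and tangential components now give the second and third equations. Each term in the sources contains a previous layer profile as a factor.

Finally, let $\mathsf m(x',\rho)$ be the volume density, with $\mathsf m(x',0)=1$. Then $\mathsf m\dive B$ is $\p_\rho(\mathsf mB^\nu)$ plus a divergence on $\Gamma$. Integrating over $\Gamma\times(0,\infty)$ gives the last assertion at every order.
\end{proof}

Thus, at stage $k$, the normal trace of $v_k$ is known in advance, and it has zero total flux.

\subsection{Remainder estimate}

\begin{proposition}\label{stab}
Let \eqref{ansatz} be a formal solution. Assume that for small $t$ in regime \emph{(P)}, or for small $\theta$ in regime \emph{(I)}, it has no layer and is the expansion of an exact smooth solution. In regime \emph{(I)} assume that $B_{-1}=0$. In regime \emph{(P)} assume that
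\begin{equation}\label{Re}
c_0:=\sup z|B_{-1}|\le\frac1{2C_H}.
\end{equation}
Then, for small $h$, this exact solution extends to a smooth solution of \eqref{D}, with $v=-w$ on $\Gamma$, on the whole time interval. It admits \eqref{ansatz} as an asymptotic expansion in every $C^k$ norm.
\end{proposition}

\begin{proof}
\textbf{Step 1: approximate solution.} Sum the velocity and pressure series by Borel's lemma. The errors in the equations are negligible. Indeed, a Taylor remainder $O(\rho^N)$ multiplied by a layer profile is $O(h^N)$, and the layers are negligible where $\chi\neq1$. We remove the errors in the divergence and in the boundary value by solving a stationary Stokes problem with negligible data. With a cut-off in $t$ or $\theta$, we make the result equal to the exact solution near the initial time.

We obtain a divergence-free $v_a$, with $v_a=-w$ on $\Gamma$, which solves \eqref{D} up to a negligible term $-R$ vanishing near the initial time. All derivatives of $v_a$ and $w$ are bounded by powers of $h^{-1}$. In regime (I), $|v_a|\le C$. In regime (P),
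\begin{equation}\label{va}
|v_a|\le\frac{c_0}{\rho}+C,\qquad|v_a+w|\le\frac Ch,\qquad|\curl v_a|\le\frac{C}{h\rho}.
\end{equation}
The remainder $r=v-v_a$ vanishes on $\Gamma$ and near the initial time, and solves
\begin{equation}\label{req}
\p_tr+\cA r=-\PP\big(\curl r\times(v_a+w+r)+\curl v_a\times r-R\big).
\end{equation}
This equation has a local smooth solution. We work on the maximal interval on which $\|\na r\|\le1$.

\smallskip
\textbf{Step 2: energy estimate.} Let $Dw$ be the symmetric gradient of $w$. An integration by parts gives $\int(\curl r\times w)\cdot r=(Dw\,r,r)$, so that
\begin{equation}\label{en}
\frac12\frac d{dt}\|r\|^2+\|\na r\|^2=-\int_\Om(\curl r\times v_a)\cdot r-(Dw\,r,r)+(R,r).
\end{equation}
In regime (I), $|Dw|\le Ch^{-2}$ and the time interval has length $h^2$. Gronwall's lemma gives, for all $N$,
\begin{equation}\label{negl}
\sup_t\|r\|^2+\int\|\na r\|^2\,dt=O(h^N).
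\end{equation}

In regime (P), by \eqref{Re}, \eqref{va} and Hardy's inequality, the first term on the right of \eqref{en} is at most $\frac12\|\na r\|^2+C\|\na r\|\|r\|$. The second term has size $h^{-1}$ but oscillates, and we remove it by modifying the energy. Let $\Xi$ be the primitive of $W$ in $\theta$ with zero mean, and set
\[
\mathcal J=(1+h^2\cA)^{-1},\qquad E=\tfrac12\|r\|^2+h\,(D\Xi\,\mathcal Jr,\mathcal Jr).
\]
For small $h$, $E$ is comparable to $\|r\|^2$. The time derivative of the added term is
\[
h^{-1}(DW\mathcal Jr,\mathcal Jr)+h\,(D\p_t\Xi\,\mathcal Jr,\mathcal Jr)+2h\,(\p_tr,\psi),\qquad\psi=\mathcal J\PP(D\Xi\,\mathcal Jr).
\]
The spectral theorem gives $\|r-\mathcal Jr\|\le h\|\na r\|$ and $\|\psi\|+h\|\na\psi\|\le C\|r\|$. The first bound yields
\[
h^{-1}\big|(DW\mathcal Jr,\mathcal Jr)-(DWr,r)\big|\le C\|\na r\|\|r\| .
\]
We estimate $h(\p_tr,\psi)$ by means of \eqref{req} and \eqref{va}:
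\begin{align*}
h|(\cA r,\psi)|+h|(\curl r\times(v_a+w),\psi)|&\le C\|\na r\|\|r\|,\\
h|(\curl v_a\times r,\psi)|&\le C\|r/\rho\|\|r\|\le C\|\na r\|\|r\|,\\
h|(\curl r\times r,\psi)|&\le Ch\|\na r\|^2\|\psi\|_{L^3}\le Ch^{1/2}\|\na r\|^2\|r\|.
\end{align*}
Since $\|\na r\|\le1$, we arrive at
\[
\frac{dE}{dt}+\frac14\|\na r\|^2\le CE+C\|R\|^2,
\]
with $C$ independent of $h$. So \eqref{negl} holds in this regime too.

\smallskip
\textbf{Step 3: higher norms.} In both regimes $|v_a+w|+|\curl v_a|\le Ch^{-2}$. Multiplying \eqref{req} by $\cA r$, we get
\[
\frac d{dt}\|\na r\|^2+\|\cA r\|^2\le Ch^{-4}\|\na r\|^2+C\|\na r\|^6+C\|R\|^2 .
\]
By \eqref{negl} and $\|\na r\|\le1$, the time integral of the right-hand side is $O(h^N)$ for all $N$. Hence $\|\na r\|$ never reaches $1$, and $r$ exists on the whole interval. It is $O(h^N)$ in $L^\infty_tH^1\cap L^2_tH^2$.

We finish with the usual bootstrap on the Stokes system \eqref{req}. No compatibility condition arises, since $r$ and $R$ vanish near the initial time. Each step costs a fixed power of $h^{-1}$, so $r$ is negligible.
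\end{proof}

\section{Proof of Theorem \ref{relax}}\label{s5}

We work in regime (P). A bar denotes the mean in $\theta$, and a tilde the part with zero mean.

\subsection{The oscillating control}
We take
\begin{equation}\label{W}
W=\sqrt2\sum_{j=1}^N2^j\big(a_j\cos4^j\theta+b_j\sin4^j\theta\big)=\sum_{j=1}^N2^j\operatorname{Re}\big(c_je^{i4^j\theta}\big),
\end{equation}
where $a_j(t),b_j(t)\in\cW$ and $c_j=\sqrt2(a_j-ib_j)$. With $\Xi$ as above, the Stokes drift is
\begin{equation}\label{S}
S:=\tfrac12\overline{[\Xi,W]}=\sum_j[a_j,b_j].
\end{equation}

The potential of the given drift $V$ is a limit in $C_c^\infty$ of finite sums $\sum_i\alpha_i(t)A_i(x)$. Apply Proposition~\ref{dense} to each $A_i$. Multiply the first field of each pair by $\alpha_i(t)$, and the second by a fixed cut-off in time equal to $1$ on the supports of the $\alpha_i$. A diagonal choice gives a sequence of fields \eqref{W}, indexed by $n$, which vanish outside a fixed compact subinterval of $(t_0,t_1)$ and satisfy, as $n\to\infty$,
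\begin{equation}\label{choice}
S\to V\ \text{ in }C^\infty(I\times\bOm),\qquad \e_k:=\sum_j\|c_j\|^2_{C^k(I\times\Gamma)}\to0\quad\text{for every }k.
\end{equation}
We omit the index $n$. The size of $W$ inside $\Om$ is not controlled. This is harmless, because $h$ will be chosen after $n$.

\subsection{The first layer profiles}
For $k=-1$, \eqref{Bk} gives the Stokes layer
\[
B_{-1}=-\sum_j2^j\operatorname{Re}\big(c_j|_\Gamma\exp(i4^j\theta-e^{i\pi/4}2^jz)\big).
\]
The sum $\sum_j2^jz\exp(-2^jz/\sqrt2)$ is bounded independently of $z$ and $N$. Hence $c_0\le C\e_0^{1/2}$, and \eqref{Re} holds for large $n$. This is the reason for taking lacunary frequencies.

For $k=0$, we have $\cU_{-1}=W|_\Gamma+B_{-1}$ and
\begin{gather*}
B_0^\nu=\int_z^\infty\dive_\Gamma B_{-1}\,dz',\qquad\cU_0^\nu=-\int_0^z\dive_\Gamma\cU_{-1}\,dz',\\
\mathsf f_0=(\Delta\rho)|_\Gamma\,\p_zB_{-1}-\big(\cU_{-1}\cdot\na'\cU_{-1}-W\cdot\na'W+\cU_0^\nu\,\p_zB_{-1}\big)^\tau .
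\end{gather*}
In particular $\bar B_0^\nu=0$. The mean $\bar B_0^\tau$ is the decaying solution of $-\p_z^2\bar B^\tau_0=\bar{\mathsf f}_0$. So the mean interior flow must slip along the wall with the velocity
\[
\sigma:=-\bar B_0|_{z=0}=\int_0^\infty z\,\bar{\mathsf f}_0\,dz .
\]
The linear term of $\mathsf f_0$ has zero mean, and so do the products of different frequencies. The contribution of the index $j$ to $\bar{\mathsf f}_0$ is $4^j$ times a quadratic expression in $c_j|_\Gamma$ and its first tangential derivatives. The coefficients of this expression are fixed, exponentially decaying functions of $2^jz$. The integration against $z\,dz$ cancels the factor $4^j$. Therefore
\begin{equation}\label{slip}
\|\sigma\|_{C^k(I\times\Gamma)}\le C_k\e_{k+1},
\end{equation}
with $C_k$ independent of $n$. Likewise, the $j$-th mode of $B_0^\nu|_{z=0}$ is $\dive_\Gamma c_j$ times a constant of modulus one. Let $\tilde v_0$ be the harmonic gradient with $\tilde v_0\cdot\nu=-B_0^\nu|_{z=0}$ on $\Gamma$. By Parseval's identity and elliptic regularity,
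\begin{equation}\label{v0t}
\overline{\|\tilde v_0\|^2_{H^k(\Om)}}\le C_k\e_{k+1}.
\end{equation}

\subsection{Construction of all the profiles}
At order $h^{k-2}$, the interior equation is
\begin{equation}\label{Ek}
\p_\theta v_k+\curl v_{k-1}\times W+\cN_{k-2}+\na q_k=0,\qquad\dive v_k=0 .
\end{equation}
The second term is absent for $k=0$. We have set $\cN_{-2}=\cN_{-1}=0$ and
\[
\cN_k=\p_tv_k-\Delta v_k+\sum_{i+j=k,\ i,j\geq0}\curl v_i\times v_j-\delta_{k0}f .
\]
Assume that the profiles of index at most $k-1$ are known. We construct those of index $k\geq0$ in four steps.

(a) Lemma~\ref{triang} gives $B_k^\nu$, $\pi_{k-1}$, $\mathsf f_k$ and the normal trace of $v_k$.

(b) The oscillating part of \eqref{Ek} gives $\tilde v_k$ up to a gradient. The divergence and the normal trace fix this gradient, by a Neumann problem. For $k=0$ we find the field $\tilde v_0$ above. It is curl free, so the mean of \eqref{Ek} holds for $k=0$ and $k=1$.

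(c) We solve the third equation of \eqref{Bk} mode by mode. Each non-zero mode has a unique Schwartz solution with the prescribed value at $z=0$. The zero mode has a unique Schwartz solution, whose value at $z=0$ is then imposed on $-\bar v_k$.

(d) We determine $\bar v_k$ from the mean of \eqref{Ek} at the index $k+2$, namely
\begin{equation}\label{mean}
\overline{\curl\tilde v_{k+1}\times W}+\bar\cN_k+\na\bar q_{k+2}=0 .
\end{equation}
By \eqref{Ek} at the index $k+1$, the field $\tilde v_{k+1}$ will be $-L_\Xi\bar v_k$, plus a gradient, plus terms that are already known. For $k=0$ there are no such terms. The operator $L_WL_\Xi+L_\Xi L_W=\p_\theta(L_\Xi^2)$ has zero mean, so by \eqref{S}
\[
-\overline{L_WL_\Xi}=\tfrac12\,\overline{L_\Xi L_W-L_WL_\Xi}=L_S .
\]
Up to a gradient and known terms, the first term of \eqref{mean} is thus $\curl\bar v_k\times S$. For $k=0$ we obtain
\begin{equation}\label{CLeq}
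\p_t\bar v_0+\curl\bar v_0\times(\bar v_0+S)-\Delta\bar v_0+\na q=f,\qquad\dive\bar v_0=0,\qquad\bar v_0|_\Gamma=\sigma,
\end{equation}
and we impose $\bar v_0(t_0)=v(t_0)$. Near $t_0$ the data of \eqref{CLeq} are those of the given relaxed trajectory. By \eqref{choice}, \eqref{slip} and (F2), $\bar v_0$ exists on $I$ for large $n$, and
\begin{equation}\label{conv}
\bar v_0\to v\quad\text{in }C^\infty(I\times\bOm)\quad\text{as }n\to\infty .
\end{equation}
For $k\geq1$, \eqref{mean} is the linearization of \eqref{CLeq} at $\bar v_0$, with a known source and a known boundary value of zero total flux. We solve it with $\bar v_k(t_0)=0$.

By induction, the layers and the oscillating parts vanish near $t_0$ and near $t_1$, where $W=0$. For $k\geq1$ the data for $\bar v_k$ vanish near $t_0$, so $\bar v_k$ is smooth and vanishes near $t_0$. We have built a formal solution which reduces to $v$ near $t_0$.

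Fix a large $n$. Proposition~\ref{stab} and \eqref{back} give, for small $h$, a controlled solution $u^h$ with $u^h(t_0)=v(t_0)$. For all $k$ and all compact sets $K\subset\Om$, it satisfies
\begin{equation}\label{uh}
\begin{aligned}
u^h(t_1)&=\bar v_0(t_1)+O(h)&&\text{in }C^k(\bOm),\\
u^h&=h^{-1}W+\bar v_0+\tilde v_0+O(h)&&\text{in }L^\infty(I;C^k(K)).
\end{aligned}
\end{equation}

\subsection{The motion of the particles}
Let $\Xi_2$ be the primitive with zero mean in $\theta$ of $\frac12[\Xi,W]-S$. Set $Z=h\Xi+h^2\Xi_2$, evaluated at $\theta=t/h^2$. This field is divergence free, tangent to $\Gamma$, and zero near $t_0$ and $t_1$. For fixed $t$, let $e^{sZ}$ be the flow of the autonomous field $Z(t,\cdot)$, and let $\Psi_t=e^{Z}$. Then $\Psi_t=\id+O(h)$, and $\Psi_t^{-1}\circ\phi^{u^h}_t$ is the flow of
\[
y^h=\Psi_t^\sharp u^h-(D\Psi_t)^{-1}\p_t\Psi_t=(e^Z)^\sharp u^h-\int_0^1(e^{sZ})^\sharp\frac{dZ}{dt}\,ds .
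\]
This field is smooth, divergence free and tangent to $\Gamma$. We use
\[
(e^{sZ})^\sharp a=a+s[Z,a]+O(h^2|a|_{C^{k+2}}),\qquad\frac{dZ}{dt}=h^{-1}W+\p_\theta\Xi_2+O(h),
\]
together with \eqref{uh}. In $L^\infty(I;C^k(K))$ we find
\begin{align*}
y^h&=\big(h^{-1}W+[\Xi,W]+\bar v_0+\tilde v_0\big)-\big(h^{-1}W+\tfrac12[\Xi,W]+\p_\theta\Xi_2\big)+O(h)\\
&=\bar v_0+S+\tilde v_0+O(h).
\end{align*}
As $h\to0$, $\int_I\|\tilde v_0(t,t/h^2)\|_{H^k}^2dt$ converges to the time integral of the left-hand side of \eqref{v0t}. In view of \eqref{choice}, \eqref{v0t}, \eqref{conv} and \eqref{uh}, a sufficiently small choice of $h=h_n$ for each $n$ gives (i) and (ii). Theorem~\ref{relax} is proved.\qed

\section{Proof of Theorem \ref{brake}}\label{s6}

Outside $K$ we cancel the velocity by carrying the fluid through $\omega$, as in Coron's return method \cite{Cor}. This is forbidden inside $K$. There we stretch the ball into a thin sheet, which makes its velocity small up to a gradient.

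\subsection{The impulsive limit}

\begin{lemma}\label{impulse}
Let $u_0$ be compatible, and let $V$ and $F$ be as in regime \emph{(I)}. Set $Y_\theta=\phi^V_\theta$ and
\[
\alpha=(Y_1)_*\Big(u_0+\int_0^1Y_\theta^*F\,d\theta\Big).
\]
For small $h$, \eqref{D} has a smooth solution on $[0,h^2]$ with $v(0)=u_0$ and $v=0$ on $\Gamma$. It is bounded in $L^\infty$ uniformly in $h$, and $\|v(h^2)-\PP\alpha\|_{L^4}\le Ch^{1/4}$.
\end{lemma}

\begin{proof}
The interior equations are
\[
\p_\theta v_k+L_Vv_k+\na q_k=\delta_{k0}F+\Delta v_{k-2}-\sum_{i+j=k-2}\curl v_i\times v_j,\qquad v_k|_{\theta=0}=\delta_{k0}u_0,
\]
where profiles of negative index are zero. We first solve this transport equation for a $1$-form, without the pressure. We then add the gradient which gives $\dive v_k=0$ and the normal trace required by Lemma~\ref{triang}. This is legitimate because $L_V$ maps gradients to gradients. Next, $B_k^\tau$ is the solution of the heat equation in \eqref{Bk} on the half-line, with zero initial value. In particular $B_{-1}=0$, $B_0^\nu=0$ and $v_0|_{\theta=1}=\PP\alpha$.

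Let $u^\flat$ be the smooth solution without force issued from $u_0$. As long as $V=F=0$, the Taylor series of $u^\flat(h^2\theta)$, with no layer, solves this recursion. By uniqueness and induction it coincides with our profiles for small $\theta$. So the data of each heat equation vanish near $\theta=0$, and $B_k$ is smooth and of Schwartz class in $z$.

Proposition~\ref{stab} now applies. It gives $v=v_0+\chi B_0+O(h)$ in $L^\infty$, and $\|\chi B_0\|_{L^4}=O(h^{1/4})$.
\end{proof}

\subsection{Flattening a ball}
The next construction uses a spiral embedding of a kind familiar in symplectic geometry \cite{Sch}.

\begin{lemma}\label{spiral}
Let $Q$ and $Q^+$ be closed concentric cubes with faces parallel to the coordinate planes, with $Q$ inside the interior of $Q^+$. For every $\eta>0$ there is a volume- and orientation-preserving embedding $g$ of a neighbourhood of $Q$ into $Q^+$ such that
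\[
|\na(x_1\circ g^{-1})|+|\na(x_2\circ g^{-1})|\le\eta\qquad\text{on }g(Q).
\]
\end{lemma}

\begin{proof}
We start in the plane, with a square $[0,L]^2$ and a larger open square. We use the theorem of Greene and Shiohama \cite{GS}: two diffeomorphic, connected, oriented, non-compact manifolds with the same finite volume are diffeomorphic by a map which preserves volume and orientation. So we may replace the larger square by a disc. This disc contains a closed annulus $\{\mathsf a_0\le\mathsf a\le\mathsf a_0+\mathsf a_1\}$ with $\mathsf a_0>0$ and $2\pi\mathsf a_1>L^2$. Here $\mathsf a$ is half the squared radius, and we denote the polar angle by $\varphi$.

Choose $c$ with $L/2\pi<c<\mathsf a_1/L$, and set
\[
\varphi=-Nx_1,\qquad\mathsf a=\mathsf a_0+cx_1+x_2/N .
\]
This map preserves area and orientation. For large $N$ it sends the square into the annulus. If two distinct points have the same angle modulo $2\pi$, then either they have the same $x_1$, or their values of $\mathsf a$ differ by at least $(2\pi c-L)/N>0$. So the map is injective. On its image $x_1=-\varphi/N$ locally, up to a constant, and this function has gradient $O(1/N)$.

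In space, take a cube $Q'$ strictly between $Q$ and $Q^+$. Map $Q$ into $Q'$ by a spiral in the variables $(x_1,x_3)$, with parameter $N$. Then map $Q'$ into $Q^+$ by a spiral in the variables $(x_2,x_3)$, with parameter $N'$. For the composition $g$, we have $\na(x_2\circ g^{-1})=O(1/N')$ and $|\na(x_1\circ g^{-1})|\le C(N')/N$. Choose $N'$ large, and then $N$.
\end{proof}

\begin{lemma}\label{flat}
Let $K\subset K_0\subset\Om$ be smooth balls, with $K$ inside the interior $D_0$ of $K_0$. Let $u_0\in C^\infty(\bOm)$ and $\eta>0$. There are $G\in C_c^\infty(\Om\setminus K)$ and a drift supported in $D_0$, with final flow map $Y$, such that
\[
\|\PP\,Y_*(u_0+G)\|_{L^4}\le\eta .
\]
\end{lemma}

\begin{proof}
By \cite{GS}, $D_0$ has volume-preserving coordinates $(x_1,x_2,x_3)$ which range over an open cube. In these coordinates choose $Q$ and $Q^+$ as in Lemma~\ref{spiral}, with $K$ inside the interior of $Q$. Integrating the third component of the $1$-form $u_0$ with respect to $x_3$, we write
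\[
u_0=dq+\alpha_1dx_1+\alpha_2dx_2\qquad\text{in }D_0 .
\]
Let $\chi_1$ be supported in the interior of $Q$ and equal to $1$ near $K$. Let $\chi_0\in C^\infty_c(\Om)$ equal $1$ on $K_0$, with $(1-\chi_0)u_0$ small in $L^4$. Set
\[
G=d(\chi_1q)+\chi_1(\alpha_1dx_1+\alpha_2dx_2)-\chi_0u_0 .
\]
Then $G$ vanishes near $K$ and near $\Gamma$.

Let $g$ be given by Lemma~\ref{spiral}. By the disc theorem \cite{Pal}, some compactly supported isotopy of $D_0$ ends with a map equal to $g$ near $Q$. By Lemmas~\ref{moser} and~\ref{cutoff}, $g$ agrees on $Q$ with the final flow map $Y$ of a drift supported in $D_0$. Now
\[
Y_*(u_0+G)=d\big((\chi_1q)\circ Y^{-1}\big)+\sum_{i=1,2}\big((\chi_1\alpha_i)\circ g^{-1}\big)\,d(x_i\circ g^{-1})+(1-\chi_0)u_0 .
\]
The first term is killed by $\PP$. The second is supported in the fixed compact set $Q^+$, and it is as small as we wish in $L^\infty$. The third is small in $L^4$. Since $\PP$ is bounded on $L^4$, the lemma follows.
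\end{proof}

\subsection{End of the proof}
Let $t_0=0$ and $\eta>0$. If $K\neq\emptyset$, fix a slightly larger smooth ball $K_0\subset D$, independent of $\eta$, and take $G$ and $Y$ from Lemma~\ref{flat}. If $K=\emptyset$, take $K_0=\emptyset$, $Y=\id$ and $G=-\chi_0u_0$, with $\chi_0\in C_c^\infty(\Om)$ such that $\|\PP(u_0+G)\|_{L^4}\le\eta$.

The set $U=\Om\setminus K$ is connected and contains $\omega$. By a partition of unity, $G=\sum_iG_i$, where each $G_i$ is supported in a ball $B_i$ given by Lemma~\ref{tour}. We define $V$ and $F$ on $[0,1]$ as follows. For each $i$ in turn, a drift supported in $U$ takes $\overline{B_i}$ into $\omega$ by a map $Y^i$. It pauses while we apply the force $F=\mu_i(\theta)Y^i_*G_i$, where $\mu_i$ is a bump function with integral $1$. It then undoes its motion. After the last of these round trips, the drift realizes $Y$.

The force is supported in $\omega$, and in Lemma~\ref{impulse} we have $\alpha=Y_*(u_0+G)$. Moreover $\phi^V_\theta(K)\subset K_0$ for all $\theta$.

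For small $h$, Lemma~\ref{impulse} gives $\|v(h^2)\|_{L^4}\le2\eta$. Since $v$ is bounded, the flow of $v+h^{-2}V$ on $[0,h^2]$ differs from $\phi^V_{t/h^2}$ by $O(h^2)$. On $[h^2,t_1]$ we use no drift and no force. By (F3), if $\eta$ is small, the solution exists up to $t_1$, the particles move by at most $C\eta$, and $\|v(t_1)\|_{C^k}\le C_k\eta$. These constants do not depend on $\eta$ or $h$. Letting $\eta\to0$ proves Theorem~\ref{brake}, with $K'$ a compact neighbourhood of $K_0$ in $D$.\qed

\section{Proof of Theorem \ref{th2}}\label{s7}

Push a small part of $\Sigma$ outwards. This gives a smooth bounded connected open set $\cO\supset\Om$ such that $\Gamma\setminus\Sigma\subset\p\cO$ and $\cO\setminus\bOm\neq\emptyset$. Choose a ball $\omega\Subset\cO\setminus\bOm$, and extend $u_0$ by zero to an element of $H^1_{0,\sigma}(\cO)$. We apply the previous results in $\cO$, with $\Om$ in the role of $D$. The restriction to $\Om$ of a controlled solution in $\cO$ solves the equations without force and vanishes on $\Gamma\setminus\Sigma$.

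Fix a smooth ball $K^+\subset\Om$ which contains $K$ in its interior. Let the fluid evolve freely during a short time $\tau$, and let $\Theta_0$ be the resulting flow map. By (F1), $u(\tau)$ is compatible and $\Theta_0\to\id$ in $C^k(K)$ as $\tau\to0$. For $k=0$ this does not require any smoothness of $u_0$. We fix $\tau<T/2$ so small that $K$ stays in $K^+$ during $[0,\tau]$ and
\begin{equation}\label{first}
\|\Phi\circ\Theta_0-\Phi\|_{C^k(K)}<\eta/2 .
\end{equation}

On $[\tau,T/2]$, Proposition~\ref{rest} brings the fluid to rest while $K^+$ stays in $\Om$. By Lemma~\ref{cutoff}, the flow map of this stage agrees near $K^+$ with some $\Theta_1\in\cG(\Om)$. By the same lemma, there is a drift $V$ on $[T/2,T]$, supported in $\Om$, whose final flow map agrees with $\Phi\circ\Theta_1^{-1}$ near $\Theta_1(K^+)$.

Let $u^n$ be given by Proposition~\ref{restrest} for this drift, so that $u^n(T)=0$. On $\Theta_1(K^+)$ the flows of $u^n$ converge uniformly to that of $V$. So they keep this set in $\Om$ for large $n$. At time $T$ they converge in $C^k$, and therefore
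\[
\phi^{u^n}_T\circ\Theta_1\circ\Theta_0\longrightarrow\Phi\circ\Theta_0\qquad\text{in }C^k(K).
\]
By \eqref{first}, the concatenation of the three stages has all the required properties when $n$ is large.\qed

\appendix
\section{Local null controllability with smooth controls}

We prove Theorem~\ref{local} by the iteration of Lebeau and Robbiano \cite{LR}. Let $\Pi_\Lambda$ be the spectral projector of $\cA$ on the eigenvalues at most $\Lambda$. We use the inequality of Chaves-Silva and Lebeau \cite{CSL}: for every non-empty open set $\omega'\subset\Om$ there is $C$ such that
\[
\|\varphi\|\le Ce^{C\sqrt\Lambda}\|\varphi\|_{L^2(\omega')}\qquad\text{for all }\Lambda\geq1\text{ and }\varphi\in\operatorname{ran}\Pi_\Lambda .
\]
Fix $\chi\in C_c^\infty(\omega)$, non-negative and equal to $1$ on a ball. The operator $\mathcal M=\Pi_\Lambda\PP\chi$ is then invertible on $\operatorname{ran}\Pi_\Lambda$, with $\|\mathcal M^{-1}\|\le Ce^{C\sqrt\Lambda}$.

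\smallskip
\textbf{One step.} Consider an interval $[0,\tau]$ with $\tau\le1$, and a datum $u_*$ with $\|\na u_*\|=a$. Let $\vartheta$ be smooth, equal to $1$ near $0$ and to $0$ on $[1/3,1]$. Set
\[
f(t)=\tau^{-1}\vartheta'(t/\tau)\,\chi\,\mathcal M^{-1}e^{-t\cA}\Pi_\Lambda u_* .
\]
With $\mathsf K=C\tau^{-1}e^{C\sqrt\Lambda}$, we have $\|f\|_{C^k}\le C_k(\Lambda/\tau)^{k+1}\mathsf Ka$. The solution $u_L$ of the Stokes system with this datum and this force satisfies
\[
\Pi_\Lambda u_L=\vartheta(t/\tau)e^{-t\cA}\Pi_\Lambda u_* .
\]
After enlarging the constant in $\mathsf K$, the norm of $u_L$ in $\mathcal X=L^\infty_tH^1\cap L^2_tH^2$ is at most $\mathsf Ka$. For $t\geq\tau/2$ there is no force and there are no low modes, so $\|\na u_L(\tau)\|\le\mathsf Ke^{-\Lambda\tau/2}a$.

We have $\|u\cdot\na u'\|_{L^2_tL^2_x}\le C\|u\|_{\mathcal X}\|u'\|_{\mathcal X}$. If $\mathsf Ka$ is small, a contraction argument therefore gives a solution of \eqref{NS} with the same force, such that $\|u\|_{\mathcal X}\le2\mathsf Ka$ and
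\begin{equation}\label{step}
\|\na u(\tau)\|\le\mathsf Ke^{-\Lambda\tau/2}a+C\mathsf K^2a^2 .
\end{equation}

\textbf{Iteration.} Starting from $t_0$, we use consecutive intervals of lengths $\tau_j=c(2/3)^j$, $j\geq0$, which accumulate at some $t'<t_1$. We take $\sqrt{\Lambda_j}=\mu_j:=L(3/2)^j$, with $L\geq1$. Then $\Lambda_j\tau_j=cL\mu_j$ and $\mathsf K_j\le e^{C_1\mu_j}$, where $C_1$ does not depend on $L$. Fix $L$ such that $cL\geq7C_1+2$.

Let $a_j$ be the value of $\|\na u\|$ at the beginning of the $j$-th interval, and set $\delta=a_0e^{5C_1L}$. We claim that $a_j\le\delta e^{-5C_1\mu_j}$ for all $j$, if $\delta$ is small. Indeed, if this holds for $j$, then \eqref{step} gives
\[
a_{j+1}\le\delta e^{-(15C_1/2+1)\mu_j}+C\delta^2e^{-8C_1\mu_j}\le\delta e^{-15C_1\mu_j/2}=\delta e^{-5C_1\mu_{j+1}} .
\]
On the $j$-th interval, the norm of $u$ in $\mathcal X$ and each $C^k$ norm of $f$ are at most $\delta e^{-4C_1\mu_j}$ times a power of $\mu_j$ and a constant. So $f$, extended by zero after $t'$, belongs to $C_c^\infty((t_0,t_1)\times\omega)$, and $\|f\|_{C^k}\le C_ka_0$. The solution tends to $0$ in $H^1$ at $t'$, and its extension by zero is the strong solution associated with $f$.

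Apply this construction to the data $u_0^n$. They are compatible and tend to $0$ in $C^\infty$. The forces vanish near $t_0$ and tend to $0$ in $C^\infty$. By (F2), the solutions are smooth and tend to $0$ in $C^\infty(I\times\bOm)$. This proves Theorem~\ref{local}.\qed

\end{document}
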